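\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator*{\Res}{Res}

\title{The Kronheimer-Mrowka formula for algebraic surfaces\\
holds modulo rational equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Kronheimer and Mrowka proved that the Donaldson series of a simply connected
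4-manifold of simple type is a finite sum
\begin{equation}\label{KM}
 e^{Q/2}\sum a_ie^{K_i},
\end{equation}
where $Q$ is the intersection form \cite{KM}. For algebraic surfaces, Brussee
combined this with the purity of the Hodge type of the Donaldson polynomials,
and obtained the following \cite{Br1}.

\begin{theorem}[Brussee]\label{old}
Let $X$ be a simply connected algebraic surface of simple type with $p_g>0$.
Then $K_i=C_i-D_i$ and $K_X=C_i+D_i$ for integral classes $C_i,D_i$ in the
closure of the effective cone.
\end{theorem}

In cohomology much more is known today. Witten \cite{Wit} predicted the $K_i$
and $a_i$ in terms of Seiberg-Witten invariants, which were computed for
surfaces in \cite{Wit,FM,Br2}. G\"ottsche, Nakajima and Yoshioka \cite{GNY2}
proved the prediction for projective surfaces with $p_g>0$ and $b_1=0$,
starting from a formula of Mochizuki \cite{Moc}. Chang and Kiem asked whether
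the condition $b_1=0$ can be dropped \cite[question 1.3]{CK}. See \cite{GKMT}
for a recent survey.

Behind theorem \ref{old} lies the fact that Donaldson polynomials are classes
of algebraic cycles on the powers of $X$. As $Q$ is the class of the diagonal,
the theorem says that every term of (\ref{KM}) is algebraic too. One may
therefore ask for an equality of cycles modulo rational equivalence. This is a
much finer question, because the Chow groups of a surface with $p_g>0$ are
infinite dimensional \cite{Mum}. We prove such an equality for every projective
surface with $p_g>0$. No assumption is made on the fundamental group, on simple
type, on the Chern classes or on the polarisation. To state it we need three
definitions.

Let $X$ be a smooth connected complex projective surface with $p_g>0$. Put
$K=K_X$ and $\chi=\chi(\cO_X)$. Chow groups $A_*$ have rational coefficients.
For divisors $C,D$ we write $CD$ for the product in $A_0(X)$ and $(CD)$ for its
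degree. Let
\[
 \tau=(K^2+c_2(X))/12\in A_0(X).
\]

First we define the cycles. Fix a polarisation $H$, a line bundle $\xi$ and an
integer $c$. Let $M$ be the moduli space of Gieseker semistable sheaves $E$ of
rank 2 with $\det E\cong\xi$ and $c_2(E)=c$. Its virtual dimension is
\[
 v=4c-(\xi^2)-3\chi .
\]
For a family $\cE$ put $\mu=c_2(\cE)-c_1(\cE)^2/4$. This class is defined even
if $\cE$ is only a twisted family. Write $\mu_i$ for $\mu$ taken on the $i$-th
factor of $X^n$, and $\pr$ for any projection to $X^n$. If all sheaves in $M$
are stable, the \emph{Donaldson cycles} are
\[
 \Gamma_n=\pr_*\bigl(\mu_1\cdots\mu_n\cap[M]^{\vir}\times[X^n]\bigr)
 \in A_v(X^n),\qquad n\ge0 .
\]
In general we follow \cite{Moc}. Let $P$ be the moduli space of pairs
$\cO_X\to E$ that are stable for a small Bradlow parameter. It has a universal
pair $\cO\to\cE$ and a virtual class of dimension $v+N-1$, where $N=\chi(E)$.
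Put $t=c_1(\det\cE|_{P\times pt})$. We twist the sheaves by $mH$ with $m\gg0$,
and use $(t/2)^{N-1}\cap[P]^{\vir}$ in place of $[M]^{\vir}$. If all sheaves
are stable this changes nothing, since $P\to M$ is then a
$\mathbb P^{N-1}$-bundle, $t/2$ is the hyperplane class on the fibres, and
$[P]^{\vir}$ is the pull-back of $[M]^{\vir}$. In the other cases, independence
of $m\gg0$ is part of the theorem.

Next fix a non zero $\omega\in H^0(K)$. Call a divisor $D$ \emph{basic} if
\[
 \dv\omega=C+D,\qquad C\ge0,\quad D\ge0,\quad (CD)=0,
\]
and put $\kappa_D=C-D$. Let $\nu:X\to X_0$ be the minimal model, $\omega_0$ the
form on $X_0$, and $E_1,\dots,E_l$ the total transforms of the exceptional
curves. By lemma \ref{divisors}, the basic divisors are the
$D=\nu^*D_0+\sum_{i\in I}E_i$ with $I\subset\{1,\dots,l\}$ arbitrary and $D_0$
in the following list. The list also defines an integer $\sw(D)$.
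\begin{itemize}
\item[(0)] In Kodaira dimension 0, $D_0=0$ and $\sw(D)=1$.
\item[(1)] In Kodaira dimension 1, let $h:X_0\to\Sigma$ be the elliptic
fibration, with multiple fibres $m_iG_i$, and write
$\dv\omega_0=h^*(\sum e_jp_j)+\sum(m_i-1)G_i$. Then
$D_0=h^*(\sum d_jp_j)+\sum a_iG_i$ with $0\le d_j\le e_j$ and $0\le a_i<m_i$,
and $\sw(D)=\prod_j(-1)^{d_j}\binom{e_j}{d_j}$.
\item[(2)] In Kodaira dimension 2, either $D_0=0$ and $\sw(D)=1$, or
$D_0=\dv\omega_0$ and $\sw(D)=(-1)^\chi$.
\end{itemize}
In case (0) $\chi$ is even, and in case (1) $\sum e_j=2g(\Sigma)-2+\chi$. So in
all cases
\begin{equation}\label{dual}
 \sw(C)=(-1)^\chi\sw(D).
\end{equation}

Finally we need an exponential for cycles. A partition $\pi$ of
$\{1,\dots,n\}$ into blocks $J$ gives a diagonal embedding
$\delta_\pi:X^\pi\to X^n$. For a series $w=\sum w_k\gamma^k/k!$ with
$w_k\in A_*(X)$ put
\[
 \langle w\rangle_{n,d}=\text{the $d$-dimensional part of }
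 \sum_\pi\delta_{\pi*}\Bigl(\mathop{\times}_{J\in\pi}w_{|J|}\Bigr).
\]
The constant term $w_0$ plays no role, and $1$ stands for $[X]$.

\begin{theorem}\label{main}
For every smooth projective surface $X$ with $p_g>0$, and all $H,\xi,c$ and
$n$, we have in $A_v(X^n)$
\[
 \Gamma_n=2^{2+(K^2)-\chi}\sum_{D\ \mathrm{basic}}(-1)^{(\xi D)}\sw(D)\,
 \Bigl\langle 4e^{\gamma/2}+4e^{\gamma/4}\kappa_D+\tfrac34\gamma\,\tau
 \Bigr\rangle_{n,v}.
\]
\end{theorem}

Pairing with powers of $\alpha+u\,pt$, where $\alpha\in H^2(X)$, we get
Witten's formula.

\begin{corollary}\label{numerical}
The invariant $\int_{[M]^{\vir}}e^{\mu(\alpha)+u\mu(pt)}$ is the part of degree
$v$ of
\[
 2^{2+(K^2)-\chi}\,e^{(\alpha^2)/2+2u}\sum_D(-1)^{(\xi D)}\sw(D)\,
 e^{(\kappa_D\alpha)},
\]
where $\alpha$ has degree $1$ and $u$ has degree $2$.
\end{corollary}

For $b_1=0$ the corollary is the theorem of \cite{GNY2}, where these integrals
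are also identified with the gauge theoretic invariants. In particular it
contains theorem \ref{old}, with $C_i,D_i$ effective and adding up to any
prescribed canonical divisor. For $b_1>0$ it answers the question of Chang and
Kiem for the algebraic invariants. Theorem \ref{main} then also evaluates all
insertions of odd classes, which were studied by physical methods in \cite{MM}.
We do not compare with gauge theory when $b_1>0$, and we do not treat higher
rank.

The theorem says more than its cohomology class already for $v=0$ and $n=1$.

\begin{corollary}
Suppose that $v=0$ and that all sheaves in $M$ are stable. Write
$[M]^{\vir}=\sum n_E[E]$. Then in $A_0(X)$
\[
 \sum n_E\bigl(4c_2(E)-\xi^2\bigr)=
 \tfrac14\Bigl(\sum n_E\Bigr)\bigl(K^2+c_2(X)\bigr).
\]
\end{corollary}

For K3 surfaces this is the rank 2 case of a theorem of Huybrechts and Voisin
on rigid stable bundles \cite{Huy,Vo2}.

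The proof of theorem \ref{main} requires the vanishing of a certain residue.
That vanishing is a family of relations among diagonals and canonical classes,
in which moduli spaces no longer appear.

\begin{theorem}\label{relations}
Let $X$ be a smooth projective surface with $p_g>0$. If $4n-5d-(K^2)+\chi$ is a
positive multiple of $4$, then in $A_d(X^n)$
\[
 \sum_{D\ \mathrm{basic}}(-1)^{(DK)}\sw(D)\,\langle\varphi^D\rangle_{n,d}=0,
\]
where
\[
 \varphi^D=\tfrac4{45}(1+\gamma)^{5/2}+\tfrac45(1+\gamma)^{5/4}\kappa_D
 +\tfrac14\log(1+\gamma)\,(K^2-\tau).
\]
\end{theorem}

For a K3 surface and $(n,d)=(3,2)$ this is the Beauville-Voisin decomposition
of the small diagonal \cite{BV}. For $n=d$, evaluation on $H^2(X)$ gives sum
rules of the kind found by Mari\~no, Moore and Peradze \cite{MMP}. The cases
$(n,d)=(1,0)$ and $(2,1)$ give the following.

\begin{corollary}
Let $X$ be minimal of general type with $p_g>0$.
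\begin{itemize}
\item[(i)] If $(K^2)=\chi$, then $c_2(X)=11K^2$ in $A_0(X)$.
\item[(ii)] If $(K^2)=\chi-1$, then $\delta_*K=K\times o+o\times K$ in
$A_1(X^2)$, where $\delta$ is the diagonal and $o=\tau-K^2$.
\end{itemize}
\end{corollary}

The plan of the proof is taken from \cite{GNY2}. Mochizuki's wall-crossing
expresses the invariant as a residue of a rational 1-form on $\mathbb P^1$, and
one passes to the other poles. One of these gives Witten's formula. Another,
the superconformal point, has to be shown to contribute nothing. In cohomology
this follows from the sum rules of \cite{MMP}. For cycles the order of the pole
grows with $n$, and those sum rules no longer control it. We remove its
contribution by comparing many values of $c$ at once (lemma \ref{kill}).

\section{Proof of theorem \ref{main} and theorem \ref{relations}}

Both theorems follow from one residue formula, proposition \ref{residue}. We
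accept it in this section and prove it in the next.

Fix integers $n,d\ge0$. We do not assume $d=v$. Put $\eta=\xi-K$ and
$\ell_D=c-(D(\xi-D))$. By Riemann-Roch $N=\chi(\xi)+\chi-c$, and
\begin{equation}\label{numbers}
 4N=5\chi+(\eta^2)-(K^2)-v,\qquad 4\ell_D=v+3\chi+((\eta+\kappa_D)^2).
\end{equation}
Note that $(\kappa_D^2)=(K^2)$. If $N+v>d$ we define
\[
 I=\pr_*\bigl(t^{N-1+v-d}\mu_1\cdots\mu_n\cap[P]^{\vir}\times[X^n]\bigr)
 \in A_d(X^n).
\]

We use the following rational functions of a variable $y$:
\[
 g=1+4y+y^2,\qquad x=\frac{y(1+y)^4}{g^3},\qquad
 \rho=\frac{(1+y)^2}{g},\qquad \sigma=\frac{1-y^2}{g}.
\]
They satisfy
\begin{equation}\label{identities}
\begin{gathered}
 2x=\rho^2(1-\rho),\qquad 3\rho-2=\frac{(1-y)^2}{g}=\frac{\sigma^2}{\rho},\\
 \theta:=x\frac{d}{dx}=\frac{y(1+y)g}{(1-y)^3}\frac{d}{dy}.
\end{gathered}
\end{equation}
Put
\[
 U_0=\tfrac34\rho^2-\rho,\qquad U_1=-\tfrac12\sigma,\qquad
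 U_2=\frac{U_0}{(3\rho-2)^2},\qquad U_3=\frac{3(1-\rho)^2}{(3\rho-2)^2}.
\]
Define $w^D=\sum_{k\ge1}w_k^D\gamma^k/k!$, with coefficients in
$A_*(X)\otimes\Q(y)$, by
\begin{equation}\label{w}
 w_k^D=\theta^{k-1}\Bigl((1+\eta)^{2-3\theta}U_0
 +\kappa_D(1+\eta)^{1-3\theta}U_1+K^2U_2+\tau U_3\Bigr).
\end{equation}
The powers of $1+\eta$ are expanded by the binomial series. Since $\eta^3=0$,
they are polynomials of degree at most 2 in $\theta$.

\begin{proposition}\label{residue}
If $(\xi H)>2(KH)$ and $N+v>d$, then $I=-\Res_{y=0}\Omega$, where
\[
 \Omega=(-1)^{\chi(-\xi)}\frac{(1-y)^{(K^2)-\chi}g^{N+v}}{(1+y)^v}
 \sum_D(-1)^{(DK)}\sw(D)\,y^{-\ell_D}\langle w^D\rangle_{n,d}\,\frac{dx}x .
\]
\end{proposition}

The form $\Omega$ is rational and takes values in a finite dimensional subspace
of $A_d(X^n)$. It can have poles only at $0,\infty,\pm1$ and the zeros of $g$.
Replacing $c$ by $c-i$ changes $(N,v,\ell_D)$ into $(N+i,v-4i,\ell_D-i)$, and
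so changes $\Omega$ into $x^i\Omega$.

\begin{lemma}\label{poles}
\begin{itemize}
\item[(i)] $\Omega$ is invariant under $y\mapsto1/y$. In particular its
residues at $0$ and $\infty$ are equal.
\item[(ii)] If $N+v>2n$, then $\Omega$ is regular at the zeros of $g$.
\item[(iii)] If $v<d$, then $\Omega$ is regular at $y=-1$. If $v=d$, its
residue there is $2^N$ times the right hand side of theorem \ref{main}.
\item[(iv)] The order of the pole at $y=1$ is at most
$k_0=12n+|(K^2)-\chi|$, whatever $\xi$ and $c$ are.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The involution fixes $x$, $\rho$ and $\theta$, and changes the sign of
$\sigma$. Since $\kappa_C=-\kappa_D$, it carries $w^D$ to $w^C$. It multiplies
the factor in front of the sum by $(-1)^{(K^2)-\chi}y^{-e}$, where
$e=2N+v+(K^2)-\chi$. By (\ref{numbers}) we have $e=\ell_C+\ell_D$. In view of
(\ref{dual}), the involution exchanges the terms of $D$ and $C$.

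(ii) At a zero of $g$ the $U_i$ have poles of order at most 2. The vector field
$\theta$ vanishes there, so it does not raise the order. Hence
$\langle w^D\rangle_{n,d}\,dx/x$ has a pole of order at most $2n+1$.

(iii) In the coordinate $\lambda=(1+y)/2$ we have
$\theta=(\frac14\lambda+O(\lambda^2))\,d/d\lambda$ and
\[
 U_0=2\lambda^2+O(\lambda^3),\quad U_1=\lambda+O(\lambda^2),\quad
 U_2=O(\lambda),\quad U_3=\tfrac34+O(\lambda).
\]
So the parts of $w_k^D$ of dimension $2$, $1$ and $0$ are
\[
 2^{2-k}\lambda^2[X]+O(\lambda^3),\qquad
 4^{1-k}\lambda\kappa_D+O(\lambda^2),\qquad
 \tfrac34\delta_{k1}\tau+O(\lambda).
\]
Therefore
\[
 \langle w^D\rangle_{n,d}=\lambda^d
 \bigl\langle4e^{\gamma/2}+4e^{\gamma/4}\kappa_D+\tfrac34\gamma\tau
 \bigr\rangle_{n,d}+O(\lambda^{d+1}).
\]
As $dx/x=(4+O(\lambda))\,d\lambda/\lambda$, the form is regular if $v<d$. If
$v=d$, we use $g(-1)=-2$ and find that the last bracket enters the residue with
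coefficient
\[
 (-1)^{\chi(-\xi)+N+v+(DK)+\ell_D}\;2^{N+2+(K^2)-\chi}\sw(D).
\]
Modulo 2 we have $\chi(-\xi)+N+v\equiv c$ and $(DK)+\ell_D\equiv c+(\xi D)$.
So the sign is $(-1)^{(\xi D)}$.

(iv) By (\ref{identities}) the $U_i$ have poles of order at most 4 at $y=1$,
and $\theta$ raises the order by at most 4. So $w_k^D$ has a pole of order at
most $4k+8\le12k$. The factors $g$, $1+y$ and $y$ are units at $y=1$.
\end{proof}

Twisting the sheaves by $mH$ changes $\xi$ and $c$, but not $v$, $\mu$ or the
signs $(-1)^{(\xi D)}$. It makes $N$ as large as we please. Note that
$x(1)=2/27$.

\begin{lemma}\label{kill}
Fix $n$ and $d$, and twist by $mH$ with $m\gg0$. Then
$\Res_{y=1}\phi(x)\Omega=0$ for every function $\phi$ holomorphic near $2/27$.
\end{lemma}

\begin{proof}
By lemma \ref{poles}(iv),
\[
 R(i)=\Res_{y=1}\,(27x/2)^i\,\Omega
\]
is a polynomial in $i$ of degree at most $k_0$, and $k_0$ does not depend on
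$m$. Choose $2k_0+2$ consecutive integers $i$ with $v-4i<d$. Then take $m$ so
large that the following holds for each of the corresponding Chern numbers
$c-i$: the semistable sheaves have no higher cohomology, and proposition
\ref{residue} and lemma \ref{poles}(ii) apply.

For $k_0+1$ of these integers the Euler characteristic $N+i$ is odd. For such
an $i$ every semistable sheaf with Chern number $c-i$ is stable. The space of
pairs is then a $\mathbb P^{N+i-1}$-bundle over the space of sheaves, and its
virtual class and the $\mu_j$ are pulled back from the base. The power of $t$
in the corresponding cycle $I$ is $(N+i-1)+(v-4i-d)$, which is less than the
dimension of the fibres. So this cycle is zero, and by proposition
\ref{residue} the residue of $x^i\Omega$ at $0$ vanishes.

By lemma \ref{poles}(i)--(iii), applied to $c-i$, the form $x^i\Omega$ now has
zero residue at every point other than $y=1$. The residue theorem gives
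$R(i)=0$. Thus $R$ has $k_0+1$ zeros and vanishes identically. This proves the
lemma for polynomials $\phi$. The residue depends only on a finite jet of
$\phi$, so the general case follows.
\end{proof}

We can now prove theorem \ref{main}. If $v<0$ both sides are zero. Otherwise
take $d=v$ and $m\gg0$. By proposition \ref{residue}, lemmas \ref{poles} and
\ref{kill}, and the residue theorem,
\[
 \Gamma_n=2^{1-N}I=-2^{1-N}\Res_{y=0}\Omega=2^{-N}\Res_{y=-1}\Omega .
\]
By lemma \ref{poles}(iii) this is the asserted formula. \qed

\medskip
To prove theorem \ref{relations} we compute the leading term of $\Omega$ at
$y=1$. We extend the coefficients to $\C$. Start with any $\xi$ and $c$, and
twist until lemma \ref{kill} holds for all $(n',d')$ with $n'\le n$ and
$d'\le d$.

By (\ref{identities}) there is a local coordinate $s$ at $y=1$ with
$s^4=\log(27x/2)$. Then $\theta=d/d(s^4)$. Write $U_1=\beta s+O(s^2)$, where
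$\beta\ne0$, and put $r=\rho-\frac23$. From (\ref{identities}) we get
\[
 r=2\beta^2s^2+O(s^3),\qquad e^{s^4}=1-\tfrac{27}4r^2(1+r).
\]
Since $U_0=-\frac13+\frac34r^2$, it follows that
\begin{gather*}
 U_0=-\tfrac13-\tfrac19s^4+\tfrac29\beta^2s^6+O(s^7),\\
 U_2=\tfrac14s^{-4}+O(s^{-3}),\qquad U_3=-\tfrac14s^{-4}+O(s^{-3}).
\end{gather*}

Write $w^D=w'+\bar w^D$, where $w'$ is the contribution to (\ref{w}) of the
terms $-\frac13-\frac19s^4$ of $U_0$. The series $w'$ is independent of $D$,
and its coefficients are polynomials in $s^4$, hence holomorphic in $x$. By the
definition of the bracket, $\langle\bar w^D\rangle_{n,d}$ is a sum of permuted
exterior products
$\langle-w'\rangle_{n-n',d-d'}\times\langle w^D\rangle_{n',d'}$. The other
factors of $\Omega$ do not depend on $(n,d)$. So lemma \ref{kill} also holds
for the form $\bar\Omega$ obtained by replacing $w^D$ with $\bar w^D$.

The derivative of $\varphi^D$ with respect to $\gamma$ is
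\[
 \tfrac29(1+\gamma)^{3/2}+(1+\gamma)^{1/4}\kappa_D
 +\tfrac14(1+\gamma)^{-1}(K^2-\tau).
\]
Comparing with the expansions above, we see that the $i$-dimensional part of
$\bar w_k^D$ is $\beta^is^{5i-4k}$ times that of $\varphi_k^D$, up to higher
powers of $s$. The terms containing $\eta$ are among the higher powers: those
with $\eta$, $\eta\kappa_D$ and $\eta^2$ have order at least $6-4k$, $1-4k$ and
$2-4k$ respectively. Write $4n-5d-(K^2)+\chi=4+4j$ with $j\ge0$. Then, up to a
non zero constant,
\[
 s^{4j}\bar\Omega=\Bigl(\sum_D(-1)^{(DK)}\sw(D)\langle\varphi^D\rangle_{n,d}
 +O(s)\Bigr)\frac{ds}s .
\]
The function $s^{4j}$ is holomorphic in $x$, so the residue is zero. This
proves theorem \ref{relations}. \qed

\section{Proof of proposition \ref{residue}}

We reduce $I$ to Hilbert schemes of points, show that the resulting cycles form
an exponential, and compute the exponent.

Let $\Div(X)$ be the scheme of effective divisors on $X$. It has a perfect
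obstruction theory with tangent complex $R\Gamma(\cO_D(D))$ \cite{DKO}. The
first lemma is a version for cycles of computations in \cite{DKO} and
\cite{CK}.

\begin{lemma}\label{divisors}
The basic divisors are those listed in the introduction. They satisfy
$\kappa_D^2=K^2$ in $A_0(X)$. In the Chow group of $\Div(X)$ we have
$[\Div(X)]^{\vir}=\sum_{D\ \mathrm{basic}}\sw(D)[D]$.
\end{lemma}

\begin{proof}
Let $\dv\omega=C+D$ with $C,D\ge0$. Put $C_0=\nu_*C$ and $D_0=\nu_*D$, and
write $D=\nu^*D_0+\sum k_iE_i$. Then
\[
 (CD)=(C_0D_0)+\sum k_i(k_i-1).
\]
Moreover $(C_0D_0)\ge0$, with equality exactly for the listed $D_0$. This is
Zariski's lemma in case (1) and the connectedness of canonical divisors in case
(2) \cite[III.8.2, VII.6.1]{BPV}. The first claim follows.

In $A_0(X)$ the $E_i$ are orthogonal to each other and to pull-backs from
$X_0$. Also $C_0D_0=0$, because either one factor is zero or both are
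pull-backs of $\Q$-divisors on $\Sigma$. Thus $K^2-\kappa_D^2=4CD=0$.

By cosection localisation \cite{KL}, the virtual class is supported on the
finite set of divisors $D\le\dv\omega$ \cite[\S3.2]{CK}. The virtual dimension
at such a $D$ is $-(CD)/2$, so only basic divisors occur. Since
$R\nu_*\cO(\sum_{i\in I}E_i)=\cO$, the map
$D_0\mapsto\nu^*D_0+\sum_{i\in I}E_i$ identifies the schemes of divisors in
corresponding classes together with their virtual classes (cf.\ the blow-up
formula of \cite{DKO}). So we may assume that $X$ is minimal. The divisor $0$
is a reduced unobstructed point. For $X$ of general type, the virtual class of
the canonical component has degree $(-1)^\chi$ \cite[th.~1.2]{CK}.

There remains case (1). Let $G=\sum a_iG_i$ with $0\le a_i<m_i$. The sheaf
$\cO_G(G)$ is filtered by the line bundles $\cO_{G_i}(jG_i)$ with
$0<j\le a_i$. These are non trivial torsion bundles \cite[III.8.3]{BPV}, so
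they have no cohomology. For $D=h^*\mathfrak d+G$ we get
\[
 Rh_*\cO_D(D)=Rh_*\cO_X\otimes\cO_{\mathfrak d}(\mathfrak d).
\]
So the tangent space at $D$ is $H^0(\cO_{\mathfrak d}(\mathfrak d))$, and the
obstruction space is dual to $H^0(h_*K|_{\mathfrak d})$. It follows that
$\mathfrak d\mapsto D$ identifies the symmetric product $\Sigma^{(k)}$ with a
smooth connected component of $\Div(X)$. Its obstruction bundle is dual to the
tautological bundle $(h_*K)^{[k]}$.

Let $e=\sum e_j$. The section of $(h_*K)^{[k]}$ given by $\omega$ vanishes on
the scheme of subdivisors of $\sum e_jp_j$. This is a fibre of the finite flat
addition map $\Sigma^{(k)}\times\Sigma^{(e-k)}\to\Sigma^{(e)}$, and it has
length $\prod\binom{e_j}{d_j}$ at $\sum d_jp_j$. Dualising the bundle gives the
sign $(-1)^k$.
\end{proof}

Let $L_1,L_2$ be line bundles on a smooth surface $S$. On
$S^{[\ell_1]}\times S^{[\ell_2]}\times S$ let $\cI_1,\cI_2$ be the universal
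ideal sheaves, and let $[\cZ]$ be the sum of the classes of the two universal
subschemes. From now on $t$ also denotes the parameter of a trivially acting
$\C^*$, and $e^t$ its standard character. Put $L_1'=L_1$, $L_2'=L_2e^t$ and
$\cE_i=\cI_i\otimes L_i'$. On $S^{[\ell_1]}\times S^{[\ell_2]}$ define
\[
 V_{ij}=\RHom(L_i',L_j')-\RHom(\cE_i,\cE_j),\qquad
 \Psi=\frac{e(L_1^{[\ell_1]})\,e(L_2^{[\ell_2]}e^t)}{e(V_{12})\,e(V_{21})} .
\]
Here $e$ is the equivariant Euler class, expanded in powers of $1/t$. The
$V_{ij}$ are push-forwards of classes supported on the universal subschemes, so
$S$ need not be compact.

\begin{lemma}\label{wall}
Assume $(\xi H)>2(KH)$ and $N+v>d$. For a basic divisor $D$ take $S=X$,
$L_1=\cO(D)$, $L_2=\xi(-D)$ and $\mu=[\cZ]-\frac14(t+\xi-2D)^2$. Then $I$ is
the $d$-dimensional part of
\[
 -(-1)^{\chi(-\xi)}\sum_D(-1)^{(DK)}\sw(D)\sum_{\ell_1+\ell_2=\ell_D}
 \pr_*(\Psi\,\mu_1\cdots\mu_n)\big|_{t=1}.
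\]
\end{lemma}

\begin{proof}
We recall Mochizuki's transition formula in rank 2 \cite[\S7.2]{Moc}. The
Bradlow parameter $\delta$ is a positive polynomial of degree at most 1. The
space $P^\delta$ of $\delta$-stable pairs is $P$ for small $\delta$ and is
empty for large $\delta$. It changes at finitely many critical values. These
correspond to the direct sums
\[
 (\cO\to I_{Z_1}(D))\ \oplus\ I_{Z_2}\otimes\xi(-D),\qquad
 D\in\Div(X),\quad Z_1\subset D,
\]
in which the first summand has the smaller Hilbert polynomial. Let $\cE_1$ and
$\cE_2$ be the universal summands, the second with weight $t$. As $\delta$
increases past a critical value, an integral over $[P^\delta]^{\vir}$ increases
by the coefficient of $t^{-1}$ in an integral over the virtual class of the
space of these sums. The new integrand is the old one, evaluated on
$\cE_1\oplus\cE_2$ and divided by the Euler class of
\[
 \cN=R\Gamma(\cE_2)-\RHom(\cE_1,\cE_2)-\RHom(\cE_2,\cE_1).
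\]
Mochizuki uses oriented pairs and the variable $t/2$, which halves both sides.
We fix the determinant by taking the fibre over $\xi\in\mathrm{Pic}(X)$.

The formula is stated in \cite{Moc} for numbers, but it is derived from an
identity of cycles (it is used in this way also in \cite{KT}). Namely, there is
a proper Deligne-Mumford master space $\mathbb M$ with a $\C^*$-action, an
equivariant perfect obstruction theory and an equivariant family of pairs. Up
to finite covers, its fixed loci are the two spaces $P^\delta$ and the space of
direct sums. The localisation formula \cite{GP} expresses
$[\mathbb M]^{\vir}$ through these loci in the equivariant Chow group. We take
the product of this identity with $X^n$, cap with
$t^{N-1+v-d}\mu_1\cdots\mu_n$, and push forward to $X^n$. The term of
$[\mathbb M]^{\vir}$ is a polynomial in the equivariant parameter, so it has no
residue. This gives the same transition formula with values in $A_*(X^n)$.

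The scheme of pairs $Z_1\subset D$ is the zero scheme of a section of
$\cO(D)^{[\ell_1]}$ on $\Div(X)\times X^{[\ell_1]}$. Its virtual class pushes
forward to
\[
 e(\cO(D)^{[\ell_1]})\cap[\Div(X)]^{\vir}\times[X^{[\ell_1]}],
\]
see \cite[\S6.3]{Moc} and \cite{GT}. By lemma \ref{divisors} we may therefore
replace $\Div(X)$ by the basic divisors, with weights $\sw(D)$. Each basic
divisor occurs, because $2(DH)\le2(KH)<(\xi H)$. The condition $c_2=c$ means
$\ell_1+\ell_2=\ell_D$. The class $\mu$ of $\cE_1\oplus\cE_2$ is the one in the
statement, and
\[
 \frac{e(\cO(D)^{[\ell_1]})}{e(\cN)}
 =t^{\chi(\xi-2D)-\chi(\xi-D)}(-t)^{\chi(2D-\xi)}\,\Psi .
\]
The integrand is homogeneous, so taking the coefficient of $t^{-1}$ is the same
as putting $t=1$ and taking the part of dimension $d$. Finally
$\chi(2D-\xi)\equiv\chi(-\xi)+(DK)$ modulo 2.
\end{proof}

Now let $S=\C^2$, with a torus acting with tangent weights
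$\epsilon_1,\epsilon_2$ and with weights $l_1,l_2$ on $L_1,L_2$. Define by
localisation
\[
 Z=\sum_\ell Z_\ell q^\ell=\sum_{\ell_1,\ell_2}q^{\ell_1+\ell_2}
 \int_{S^{[\ell_1]}\times S^{[\ell_2]}}\Psi,\qquad
 f(q)=\sum_{\ell\ge1}f_\ell q^\ell=\epsilon_1\epsilon_2\log Z .
\]
For a projective surface $S$ we give $\gamma$ the value
$\sum_{i=1}^nz_i\Delta_{0i}$ on $S\times S^n$. Here the $\Delta_{0i}$ are
diagonals, and the $z_i$ are variables with $z_i^2=0$. We write $\int_S$ for
the push-forward along the first factor. Then $\int_S\gamma\mu=\sum z_i\mu_i$.
If $w_0=0$, the coefficient of $z_1\cdots z_n$ in $\exp\int_Sw(\gamma)$ is
$\sum_d\langle w\rangle_{n,d}$.

\begin{lemma}\label{exponential}
Each $f_\ell$ is a power series in $l_1$, $l_2$, $\epsilon_1+\epsilon_2$ and
$\epsilon_1\epsilon_2$ over $\Q[t,t^{-1}]$. On a smooth projective surface $S$,
substitute $c_1(L_1)$, $c_1(L_2)$, $-K_S$ and $c_2(S)$ for these variables.
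Then, modulo rational equivalence on $S^n$,
\[
 \sum_{\ell_1,\ell_2}q^{\ell_1+\ell_2}
 \pr_*\Bigl(\Psi\exp\int_S\gamma[\cZ]\Bigr)=\exp\int_Sf(qe^\gamma).
\]
\end{lemma}

\begin{proof}
We use the induction of Ellingsrud, G\"ottsche and Lehn \cite{EGL}. It is
carried out for two Hilbert schemes in \cite[\S5]{GNY1} and in Chow groups in
\cite{Vo1}. One step pulls a class back along the map
$S^{[k-1,k]}\to S^{[k]}$ of degree $k$, and pushes it forward along
$S^{[k-1,k]}=\mathbb P(\cI)\to S^{[k-1]}\times S$. It uses two facts. The
quotient of the two ideal sheaves is the tautological line bundle $\cO(1)$,
placed on the graph of the residual point. The powers of $c_1(\cO(1))$ push
forward to Segre classes of $\cI$. Both facts hold in equivariant Chow groups
for any smooth quasi-projective $S$, connected or not. All maps involved are
proper and commute with the Hilbert-Chow maps.

After $\ell=\ell_1+\ell_2$ steps we arrive on $S^\ell$. By the first fact,
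$\exp\int_S\gamma[\cZ]$ has become $\prod_{j=1}^\ell e^{\gamma_j}$, where
$\gamma_j$ is $\gamma$ on the $j$-th factor. The class $\Psi$ has become a
universal expression in diagonals and in the Chern classes of $S,L_1,L_2$ on
the factors. Summing over $\ell_1+\ell_2=\ell$ and symmetrising, we write this
expression as $\psi_\ell/\ell!$, where
\[
 \psi_\ell=\sum_\pi\delta_{\pi*}(u_\pi).
\]
Here $\pi$ runs over the partitions of $\{1,\dots,\ell\}$, and $u_\pi$ is a
universal power series in the Chern classes on the factors of $S^\pi$. The
classes $\psi_\ell/\ell!$ and $\sum_{\ell_1+\ell_2=\ell}\Psi$ have the same
push-forward to the symmetric product $S^{(\ell)}$.

We claim that $u_\pi=\prod_{J\in\pi}|J|!\,f_{|J|}$, each factor being taken in
the variables of its block. Let $S$ be a disjoint union of copies of $\C^2$
with independent weights, one copy for each $J\in\pi$. Consider the fixed point
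of $S^\ell$ whose $j$-th coordinate is the origin of the copy $J\ni j$.
Restrict $\psi_\ell$ to this point and divide by the Euler class of the tangent
space. By localisation we get
\[
 \sum_{\pi'\text{ refining }\pi}
 \frac{u_{\pi'}}{\prod_{J'\in\pi'}\epsilon_1\epsilon_2}
 =\prod_{J\in\pi}|J|!\,Z_{|J|},
\]
where each $J'$ carries the variables of the block of $\pi$ containing it.
Since $Z=\exp(f/\epsilon_1\epsilon_2)$, the claimed values of the $u_{\pi'}$
satisfy the same equation. The claim follows by induction, starting from the
finest partition. In particular $f_\ell$ is a power series.

The left hand side of the lemma is now
\[
 \sum_\ell\frac{q^\ell}{\ell!}\sum_\pi\prod_{J\in\pi}|J|!
 \int_Sf_{|J|}e^{|J|\gamma}
 =\exp\sum_{\ell\ge1}q^\ell\int_Sf_\ell\,e^{\ell\gamma}.\qedhere
\]
\end{proof}

The series in the next lemma were computed in other coordinates in
\cite{GNY2}, using the Seiberg-Witten curve. We derive them from Lehn's formula
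for Segre numbers. Since $x=y+O(y^2)$, we may regard
\[
\begin{aligned}
 F_0&=\tfrac12\log\rho+\tfrac98(1-\rho)^2,&\qquad F_2&=\log\sigma,\\
 F_1&=\tfrac12\log(x/y)+\tfrac32(1-\sigma),& F_3&=\log(\rho^2/\sigma)
\end{aligned}
\]
as power series in $x$ without constant term. By (\ref{identities}) we have
$\theta\rho=\rho(1-\rho)/(2-3\rho)$ and $\theta\log y=\rho^2/\sigma^3$.
Differentiation gives
\begin{equation}\label{derivatives}
 \theta F_0=U_0+\tfrac14,\quad \theta F_1=U_1+\tfrac12,\quad
 \theta F_2=U_2+\tfrac14,\quad \theta F_3=U_3 .
\end{equation}
Hence $(2-3\theta)F_0=\log\rho+\frac32(1-\rho)$, and
\begin{equation}\label{ode}
 (1-3\theta)(2-3\theta)F_0=\log\rho,\qquad
 (1-3\theta)F_1=\tfrac12\log(x/y).
\end{equation}

\begin{lemma}\label{series}
On a smooth projective surface put $b=t+l_1+l_2-K$ and $\kappa=K-2l_1$, where
$l_i=c_1(L_i)$. If $\kappa^2=K^2$ in $A_0$, then
\[
 f(q)=b^2F_0(q/b^3)+b\kappa F_1(q/b^3)+K^2F_2(q/b^3)+\tau F_3(q/b^3).
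\]
\end{lemma}

\begin{proof}
The localisation sum $Z$ is Nekrasov's partition function of rank 2 with one
fundamental matter field. In the notation of \cite[\S3.4]{Ohk}, its parameters
are $a_1=l_1$, $a_2=t+l_2$ and $m_1=(\epsilon_1+\epsilon_2)/2$. It depends on
them only through $a_1+a_2+2m_1=b$ and $a_2-a_1=b+\kappa$. It is homogeneous of
degree 0 if $q$ has degree 3. By [loc.\ cit.] it is invariant under
$(\epsilon_1,\epsilon_2)\mapsto(-\epsilon_1,-\epsilon_2)$ with $a_1,a_2,m_1$
fixed.

So when $f$ is expanded in $\kappa$, $K$ and $c_2$ with $b$ fixed, the only
monomials of degree at most 2 are $1,\kappa,\kappa^2,K^2$ and $c_2$. Therefore
the asserted formula holds with some universal series $\tilde F_i$, without
constant term, in place of the $F_i$.

To find them, apply lemma \ref{exponential} with $n=0$, $t=1$, $q=x$ and
$L_1=\cO$. Then $\kappa=K$, and $b=1+\eta$ with $\eta=l_2-K$. The right hand
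side is the exponential of
\begin{equation}\label{scalar}
 \tfrac12(\eta^2)(1-3\theta)(2-3\theta)\tilde F_0
 +(\eta\kappa)(1-3\theta)\tilde F_1+(K^2)\tilde F_2+\chi\tilde F_3 .
\end{equation}
On the left, $e(\cO^{[\ell_1]})=0$ for $\ell_1>0$. For $\ell_1=0$ we have
$V_{12}=L_2^{[\ell_2]}e^t$, and by Serre duality
$V_{21}=(L^{[\ell_2]}e^t)^\vee$ with $L=\eta+2K$. So the left hand side is the
Segre series $\sum z^\ell\int s_{2\ell}(L^{[\ell]})$ at $z=-x$. By Lehn's
formula \cite{Leh}, proved in \cite{Vo3,MOP}, this series equals
\[
 \frac{(1-k)^{(LK)-2(K^2)}(1-2k)^{((L-K)^2)+3\chi}}
 {(1-6k+6k^2)^{(L(L-K))/2+\chi}},\qquad
 z=\frac{k(1-k)(1-2k)^4}{(1-6k+6k^2)^3}.
\]
The substitution $k=-y/(1-y)$ gives $z=-x$ and turns it into
\[
 \rho^{(\eta^2)/2}(x/y)^{(\eta K)/2}\sigma^{(K^2)}(\rho^2/\sigma)^\chi .
\]
As the surface and $\eta$ vary, the vectors $((\eta^2),(\eta K),(K^2),\chi)$
span $\Q^4$. The operators $1-3\theta$ and $2-3\theta$ are invertible on
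$\Q[[x]]$. Comparing with (\ref{ode}) we get $\tilde F_i=F_i$.
\end{proof}

It remains to put the lemmas together. Take $L_1,L_2$ as in lemma \ref{wall},
and put $t=1$ and $q=x$. Then $b=1+\eta$, $\kappa=\kappa_D$ and
$\mu=[\cZ]-\frac14(b+\kappa_D)^2$. Lemma \ref{exponential} gives
\[
 \sum_{\ell_1,\ell_2}x^{\ell_1+\ell_2}\pr_*\bigl(\Psi\,e^{\sum z_i\mu_i}\bigr)
 =\exp\int_X\Bigl(f(xe^\gamma)-\tfrac14\gamma(b+\kappa_D)^2\Bigr).
\]
Lemma \ref{series} applies, by lemma \ref{divisors}. We have
$F_i(xe^\gamma/b^3)=e^{\gamma\theta}b^{-3\theta}F_i$. So by (\ref{derivatives})
and (\ref{w}), the last integrand is $f(x)+w^D(\gamma)$. The term $f(x)$
contributes the exponential of (\ref{scalar}), which is
\[
 \rho^{(\eta^2)/2}(x/y)^{(\eta\kappa_D)/2}\sigma^{(K^2)}(\rho^2/\sigma)^\chi
 =(x/y)^{\ell_D}\,\frac{(1-y)^{(K^2)-\chi}g^{N+v}}{(1+y)^v}.
\]
The equality follows on comparing the exponents of $1+y$, $1-y$ and $g$, using
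(\ref{numbers}). Taking the coefficient of $x^{\ell_D}z_1\cdots z_n$, we find
that the $d$-dimensional part of
$\sum_{\ell_1+\ell_2=\ell_D}\pr_*(\Psi\mu_1\cdots\mu_n)|_{t=1}$ is
\[
 \Res_{y=0}\ \frac{(1-y)^{(K^2)-\chi}g^{N+v}}{(1+y)^v}\,
 y^{-\ell_D}\langle w^D\rangle_{n,d}\,\frac{dx}x .
\]
Substituting this in lemma \ref{wall} proves the proposition. \qed

\end{document}
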